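# Negative mass, noncompactness and nonexistence of minimizers for the GJMS operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** The general compactness theorems for constant $Q$-curvature of order $2k$ assume that the GJMS operator has a positive Green function and positive mass. For $k=1$ the second assumption follows from the first, except on the sphere. We show that this fails for every $k\ge2$ in every dimension $n>2k$, and that compactness then fails as well, for a fixed smooth metric. In dimension $2k+1$ the operator can be taken positive definite. In that dimension we also find manifolds whose higher-order Yamabe constant equals that of the sphere and is not attained.

## 1. Introduction

Let $(M,g)$ be a closed Riemannian manifold of dimension $n>2k$, and put
$$s=\frac{n-2k}{2},\qquad p=\frac{n+2k}{n-2k}.$$
Let $P=P_g$ be the GJMS operator of order $2k$ [GJMS], multiplied by the positive constant that makes $\Gamma(x,y)=|x-y|^{-2s}$ its fundamental solution on $\mathbb R^n$. Our Laplacians are nonnegative. Conformal metrics of constant positive $Q$-curvature correspond to solutions of
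$$Pu=u^p,\qquad u>0. \tag{1}$$
The associated variational constant is
$$Y(M)=\inf_{u\ne0}\ \|u\|_{p+1}^{-2}\int_M uPu .$$
We reserve the name *Yamabe constant* for the case $k=1$.

Call $(M,g)$ **admissible** if it is connected, $\ker P=0$, and the Green function $G$ of $P$ is positive. A *flat chart* is a conformal chart, with functions rescaled to the Euclidean metric by the covariance law of $P$. In a flat chart $G=\Gamma+H$ with $H$ smooth. The **mass** at $x$ is $H(x,x)$, and its sign does not depend on the chart. We write LCF for locally conformally flat.

### Previous results

*Compactness.* Following Khuri–Marques–Schoen [KMS] for $k=1$ and Li–Xiong [LX] for $k=2$, Mazumdar and Premoselli [MP] treated all $k$. They proved that the solutions of (1) form a compact set on admissible manifolds of positive mass, if the manifold is LCF or $n\le 2k+5$.

Gong, Kim and Wei [GKW1, GKW3] reached the sharp range $n\le n_*(k)$, still assuming positive mass. Here $2k+16\le n_*(k)\le 2k+20$ for $k\ge2$, and $n_*(k)\le2k+19$ for $k\ge4$. Noncompact admissible examples other than the round sphere were known only for $n>n_*(k)$ [Br, WZ, GKW1, GKW2].

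*Positive mass.* For $k=1$, the positive mass theorem gives positive mass on every admissible manifold not conformal to the sphere. For $k=2$ the same holds if the Yamabe constant is positive [HR, GM, HY, ALL]. Whether this condition can be removed is asked in [GKW1, Remark 1.2].

For $k\ge3$, positivity is known only in special cases. These include spherical space forms [Mic], Kleinian manifolds of small Poincaré exponent [QR], and certain perturbations of the round metric [GKW3]. The general case is left open in [MP] and [GKW3].

*Minimizers.* For $k=1$, Aubin and Schoen proved that $Y(M)<Y(S^n)$ unless $M$ is conformal to the sphere, so $Y(M)$ is always attained. For general $k$, Mazumdar and Vétois [MV] obtain the strict inequality from nonzero Weyl curvature when $n\ge 2k+4$, or from positive mass.

### New results

**Theorem A.** *For every $k\ge2$ and $n>2k$ there is an admissible LCF $n$-manifold whose mass is negative at some point.*

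**Theorem B.** *For every $k\ge2$ and $n>2k$ there is an admissible $n$-manifold, with a $C^\infty$ metric and not diffeomorphic to the sphere, on which (1) has solutions $u_j$ with $\max u_j\to\infty$.*

**Supplement.** *The manifolds in Theorems A and B can be chosen with the following additional properties.*

1. *If $n=2k+1$, then $P$ is positive definite. If moreover $k\ge4$, the Yamabe constant is positive too.*
2. *If $k\ge5$, and $n$ is even or $n\le 2k+19$, then the Yamabe constant is positive.*

**Theorem C.** *For every $k\ge2$ and $n=2k+1$ there is a closed manifold $M$, locally isometric to $\mathbb H^4\times S^{n-4}$, on which $P$ is positive definite, the mass is negative everywhere, and $Y(M)=Y(S^n)$ is not attained. Its scalar curvature is positive if $k\ge4$.*

Thus the mass hypothesis in the compactness theorem of [GKW3] cannot be removed, for any $k\ge2$ and in any dimension. An admissible manifold has a conformal metric of positive $Q$-curvature, given by $u=G1$, so the question of [GKW1] has a negative answer. For $k\ge5$, adding positive scalar curvature does not restore compactness anywhere in the range $n\le n_*(k)$.

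We do not claim that $P$ is positive definite in Theorems A and B when $n\ge2k+2$, or that $G>0$ in Theorem C. The case $k=3$ with positive Yamabe constant remains open.

### Method

Section 2 shows that attaching many small handles replaces $P$, in the limit, by $P-V$, where $V$ is any integral operator with smooth nonnegative symmetric kernel. The point is that the sign of the Green function can be controlled everywhere, including inside the handles. Theorem A then reduces to finding a suitable $V$, which is done in Sections 3 and 4. In Section 5 we balance negative against positive mass and create concentrated solutions one after another.

Homogenization by handles is known for the Laplacian, from work of Boutet de Monvel–Khruslov, Dal Maso–Gulliver–Mosco and others; see [AP]. Summing metric perturbations on shrinking scales goes back to Berti–Malchiodi [BM] and Brendle [Br].

## 2. Attaching necks

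In this section $k\ge1$, and $M$ is closed, LCF and possibly disconnected. A *kernel* is a symmetric function $V\in C^\infty(M\times M)$, acting as an integral operator.

Suppose that $P-V$ is invertible. Let $G$ be its Green function and write $G_y=G(\cdot,y)$. In a flat chart $G=\Gamma+H$, and $H$ is smooth because $(P_x+P_y)H$ is smooth. So the mass of $G$ is defined.

### 2.1 An exact formula

Fix at every point a flat chart of radius $2r_0$, centred and isometric at that point, with uniform bounds. *Neck data* consist of:

- finitely many points $z_i$, with coordinates $x_i$ and coordinate balls $B_i(\cdot)$;
- an involution $i\mapsto i'$ without fixed points;
- radii $\varepsilon_i=\varepsilon_{i'}<r/8$, where $r<r_0/3$ and the balls $B_i(3r)$ are disjoint.

Let $\Omega$ be the complement of the open balls $B_i(\varepsilon_i)$. Gluing its boundary spheres by the inversions $x_{i'}=x_i^*:=\varepsilon_i^2x_i/|x_i|^2$ gives a closed LCF manifold $M'$.

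Let $\chi_i=\chi(|x_i|/r)$, where $0\le\chi\le1$, $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. For a function $u$ on $M$, define
$$K_iu=\Big(\frac{\varepsilon_i}{|x_i|}\Big)^{2s}u(x_i^*),\qquad Tu=u+\sum_i\chi_iK_iu\ \text{ on }\Omega,$$
$$f_i(u)=-[P,\chi_i]K_iu,\qquad Fu=\sum_if_i(u).$$
Here $u(x_i^*)$ is read in the chart at $z_{i'}$, so $K_i$ is a Kelvin transform. The function $f_i(u)$ is supported in $r/2\le|x_i|\le r$, and depends only on $u$ in $B_{i'}(\varepsilon_i/4)$.

**Lemma 1.** *If $P-F$ is injective on $M$, then $P$ is invertible on $M'$. For $y\in\Omega$ its Green function is $G'(\cdot,y)=Tu$, where $(P-F)u=\delta_y$ and $u-G_y$ is smooth.*

*Proof.* The operator $F:W^{2k,2}\to L^2$ is compact, so $P-F$ is invertible. Suppose that $(P-F)u=f$, with $f$ supported in the interior of $\Omega$. Near a neck, $Tu=u+K_iu$ is invariant under the gluing, so it is smooth there on $M'$.

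We have $Pu=0$ on the removed balls. Hence $PK_iu=0$ for $|x_i|\ge\varepsilon_i$, and $PTu=Pu-Fu=f$. So the self-adjoint operator $P$ on $M'$ has dense range and is invertible.

For $f=\delta_y$, take $u=G_y+(P-F)^{-1}(F-V)G_y$. The second term is smooth and depends continuously on $y\in\Omega$, so the formula extends to $y\in\partial\Omega$. ∎

Suppose that $Pu=0$ on the balls $B_i(\varepsilon_i/2)$, and put
$$a_i=\varepsilon_i^{2s}u(z_{i'}),\qquad b_i=\varepsilon_i^{2s}\sup_{B_{i'}(\varepsilon_i/2)}|u| .$$
Interior estimates give, with the corresponding bounds on derivatives,
$$K_iu=|x_i|^{-2s}\big(a_i+O(b_i\varepsilon_i/|x_i|)\big)\qquad\text{for }|x_i|\ge4\varepsilon_i. \tag{2}$$
Thus $\|f_i\|_1\le Cb_i$. On $\mathbb R^n$, the decaying function $(1-\chi_i)K_iu$ equals $\Gamma f_i$. Comparing the two at infinity gives $\int f_i\,dx_i=a_i$. Therefore, for Lipschitz $\varphi$,
$$\int\varphi f_i=a_i\varphi(z_i)+O(rb_i), \tag{3}$$
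and
$$Gf_i=\begin{cases}(1-\chi_i)K_iu+a_iH(\cdot,z_i)+O(rb_i)&\text{in }B_i(r_0),\\ a_iG(\cdot,z_i)+O(rb_i)&\text{elsewhere.}\end{cases} \tag{4}$$

### 2.2 Many handles

**Proposition 2.** *Let $M$ be connected, and let $V\ge0$ be a kernel with $P-V$ invertible. Take a sequence of neck data with equal radii $\varepsilon_i=\varepsilon$ such that*
$$r\to0,\qquad \varepsilon^{2s}\le Cr^n,\qquad \varepsilon^{2s}\sum_i\delta_{(z_i,z_{i'})}\rightharpoonup V\,dv\,dv. \tag{5}$$

*(a) Eventually $P$ is invertible on $M'$. If all $z_i$ avoid a fixed neighbourhood of $x_0$, then the mass of $M'$ at $x_0$ tends to the mass of $G$ at $x_0$.*

*(b) If $G>0$, then eventually $M'$ is admissible.*

*Proof.* Note that $\varepsilon/r\to0$. Define
$$\|u\|_*=\|u\|_1+\varepsilon^{2s}\sum_i\sup_{B_i(\varepsilon/2)}|u|.$$
For large $L$, write $G=G^L+G_L$ with $G^L=\min(G,L)$. Then $G^L$ is Lipschitz. Also $0\le G_L\le Cd^{-2s}$, and $G_L$ is supported where the distance $d$ is at most $CL^{-1/2s}$.

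The balls $B_i(r)$ are disjoint and $\varepsilon^{2s}\le Cr^n$. Comparing sums with integrals therefore gives
$$\int G_L(\cdot,x)+\varepsilon^{2s}\sum_{i:\ x\notin B_i(r/2)}\ \sup_{B_i(\varepsilon)}G_L(\cdot,x)\le\omega(L), \tag{6}$$
where $\omega(L)\to0$ as $L\to\infty$, uniformly in $x$ and along the sequence. In particular $\|G_y\|_*\le C$ for $y\in\Omega$, since the ball nearest to $y$ contributes at most $C$.

*Step 1: limits of solutions.* Consider solutions of $(P-F)u=c\,\delta_y$ with $y\in\Omega$, $0\le c\le1$ and $\|u\|_*$ bounded. Then
$$u=cG_y+v,\qquad v=G(Fu-Vu).$$
The functions $Vu$ are uniformly bounded. The functions $Fu$ are bounded in $L^1$ and vanish on every $B_i(r/2)$. Pass to a subsequence along which $c$ and $y$ converge, and $Fu-Vu$ converges weakly to a measure $\nu$. Then $G^L(Fu-Vu)\to G^L\nu$ uniformly, so (6) gives
$$\limsup\|v-G^L\nu\|_*\le C\omega(L). \tag{7}$$

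For a function $w$, put
$$Ew=\varepsilon^{2s}\sum_iw(z_{i'})\delta_{z_i}-Vw.$$
The total variation of $Ew$ is at most $C\|w\|_*$. By (5), $Ew\rightharpoonup0$ whenever $w$ converges uniformly to a continuous function. Hence (7) gives $Ev\rightharpoonup0$. By (3),
$$\nu=\lim Eu=\lim c\,EG_y=\lim c\,EG_L(\cdot,y)\ \ge\ -C\omega(L)\,dv .$$
Letting $L\to\infty$, we find that $\nu\ge0$.

If $c\to0$, then $\nu=0$, and $\|u\|_*\to0$ by (7). Apply this to solutions normalized by $\|u\|_*=1$. It shows that $P-F$ is eventually injective, and that the solutions with $c=1$ satisfy $\|u\|_*\le C$ uniformly in $y\in\Omega$.

Now let $c=1$ and $y=x_0$. For large $L$, the function $G_L(\cdot,x_0)$ vanishes on all the $B_i(r)$. So again $\nu=0$, and $v(x_0)=o(1)+O(\omega(L))$. With Lemma 1, this proves (a).

*Step 2: a lower bound.* Assume $G>0$ and $c=1$. In the chart at $z_i$, the difference between $|x_i|^{-2s}$ and $G_L(\cdot,z_i)$ is bounded in terms of $L$. So (2) and (4) give
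$$Gf_i(x)=a_iG^L(x,z_i)+\varepsilon^{2s}(1-\chi_i(x))G_L(x,z_i)\,u(x_i^*)+b_i\,O_L\big(o(1)+\chi_i(x)\big).$$
Summing over $i$, we obtain, uniformly in $x\in M$,
$$\begin{aligned}u(x)={}&G(x,y)+G^L\nu(x)+\varepsilon^{2s}\sum_i(1-\chi_i(x))G_L(x,z_i)\,u(x_i^*)\\&+O(\omega(L))+O_L\Big(o(1)+\sum_ib_i\chi_i(x)\Big).\end{aligned} \tag{8}$$
Here $G^L\nu\ge0$.

The supremum of the negative part $u^-$ is finite. By (6) and (8),
$$\sup u^-\le C\omega(L)\sup u^-+C_L.$$
Hence $u\ge-C$. The third term on the right of (8) is then at least $-C\omega(L)$. Taking $L$ large, we conclude that
$$\liminf u(x)>0\quad\text{along any sequence of points with }\sum_ib_i\chi_i(x)\to0. \tag{9}$$

*Step 3: positivity.* Suppose that $G'(x,y)\le0$ along a subsequence, with $x,y\in\Omega$. By (4) we have $|v|\le Cr^{-2s}$. Consequently
$$b_i\le C\varepsilon^{2s}d(y,z_{i'})^{-2s}+C(\varepsilon/r)^{2s}.$$

If $\varepsilon^{-1}\min_jd(y,z_j)\to\infty$ along a subsequence, then $\max_i b_i\to0$. By (9), eventually $u>0$ on $M$, so $Tu>0$. This is a contradiction. Since $G'$ is symmetric, the same argument applies to $x$.

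So $x$ and $y$ lie within $O(\varepsilon)$ of points $z_i$ and $z_j$, respectively. There are two cases.

- If $j\notin\{i,i'\}$, then $b_i,b_{i'}\to0$. By (9), $u(x)$ and $u(x_i^*)$ are positive, so $Tu(x)>0$.
- If $j\in\{i,i'\}$, then $TG_y(x)\ge C^{-1}\varepsilon^{-2s}$, while $|Tv|\le Cr^{-2s}$. Again $Tu(x)>0$.

Both cases contradict $G'(x,y)\le0$. ∎

**Lemma 3.** *If $P$ is positive definite on $M$ and the points $z_i$ are fixed, then $P$ is positive definite on $M'$ when all the $\varepsilon_i$ are small.*

*Proof.* Give $M\setminus\{z_i\}$ a conformal metric equal to $|x_i|^{-2}|dx_i|^2$ near each $z_i$. Since $n>2k$, the inequalities of Gårding and Hardy give $\int uPu\ge c\|u\|^2_{W^{k,2}}$ in this metric, for compactly supported $u$.

The manifold $M'$ is obtained by joining the ends into cylinders of length at least $\ell$, where $\ell\to\infty$. Choose cutoffs with $\eta_1^2+\eta_2^2=1$ and derivatives $O(1/\ell)$, such that $\eta_1$ vanishes in the middle of each cylinder and $\eta_2$ is supported in the cylinders. The inequality above applies to both functions $\eta_ju$. The lemma follows from
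$$\int uPu=\sum_j\int\eta_ju\,P(\eta_ju)+O(1/\ell)\|u\|^2_{W^{k,2}}.\qquad∎$$

**Corollary 4.** *Let $k\ge2$, let $M$ be connected, and let $V\ge0$ be a kernel. Suppose that $P-V$ has a positive Green function with negative mass at $x_0$. Then some $M'$ is admissible and has negative mass at $x_0$. It can be chosen so that:*

- *if $P$ and $P-V$ are positive definite on $M$, then $P$ is positive definite on $M'$;*
- *if $M$ has positive Yamabe constant, then so has $M'$.*

*Proof.* First replace $V$ by $\zeta(x)V(x,y)\zeta(y)$, where $0\le\zeta\le1$ vanishes near $x_0$ and equals $1$ outside a small ball. The change $V'$ is bounded and supported on a set of small measure. Since $G$ is uniformly integrable, $GV'$ has small norm on $L^\infty$, and the kernel $GV'G$ is uniformly small. By the Neumann series, the Green function changes uniformly little. All the hypotheses persist.

Next triangulate $M$ into small cells $\Omega_a$, and put $r=c\,\varepsilon^{2s/n}$. For $a<b$, join $\Omega_a$ to $\Omega_b$ by
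$$\Big\lfloor\varepsilon^{-2s}\iint_{\Omega_a\times\Omega_b}V\Big\rfloor$$
necks. This uses at most $C\varepsilon^{-2s}|\Omega_a|$ points of $\Omega_a$. If $c$ is small, independently of the triangulation, there is room for disjoint balls $B_i(3r)$ once $\varepsilon$ is small. Letting the mesh tend to zero slowly gives (5), with points that avoid a neighbourhood of $x_0$. Proposition 2 gives the first assertion.

For definiteness, shrink all radii to $t^{1/2s}\varepsilon$, with $0<t\le1$. Every $P-tV$ with $t\in[0,1]$ is positive definite. Apply Proposition 2(a) along arbitrary convergent sequences of values of $t$. It shows that eventually $P$ is invertible on $M'$ for all $t\in(0,1]$ at once. By Lemma 3 it is positive definite for small $t$. By continuity of the eigenvalues it is positive definite for $t=1$.

The same argument applies to the conformal Laplacian. Its limiting kernel in (5) is zero, because $n-2>2s$. ∎

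### 2.3 Connected sums

**Lemma 5.** *Let $N_1,\dots,N_J$ be admissible LCF manifolds with masses $A_j$ at marked points. Attach them to $S^n=\mathbb R^n\cup\{\infty\}$ at distinct points $z_j\in\mathbb R^n\setminus\{0\}$, with radii $t_j\varepsilon$, where $t$ ranges over a compact subset of $(0,\infty)^J$. For small $\varepsilon$ the connected sum is admissible. Near $(0,0)$, the regular part of its Green function satisfies*
$$\varepsilon^{-4s}H'(x,y)\longrightarrow\sum_jt_j^{4s}A_j\,\Gamma(x,z_j)\Gamma(z_j,y),$$
*smoothly and uniformly in $t$.*

*Proof.* Let $M$ be the disjoint union, with a metric on $S^n$ that is Euclidean on a large ball. Take $V=0$ and $r=\sqrt\varepsilon$. The index $i$ runs over both ends of all the necks.

By (4), $|Gf_i|\le Cb_i$ on all the removed balls. So $GF$ multiplies $\sum b_i$ by at most $C\varepsilon^{2s}$. Hence $P-F$ is injective, and
$$G'(\cdot,y)=G_y+\sum_{l\ge0}w^l,\qquad w^l=\sum_iw_i\big((GF)^lG_y\big),\qquad w_i(u)=Gf_i(u)+\chi_iK_iu.$$
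The term $w^l$ accounts for $l+1$ passages through necks.

Let $\tau_i=\varepsilon^{2s}d(\cdot,z_i)^{-2s}$ on the component of $z_i$, and $\tau_i=0$ elsewhere. Put $\tau=\sum\tau_i$, which is bounded on $\Omega$. By (4),
$$|w_i(u)|\le C\tau_i\sup_{B_{i'}(\varepsilon_i)}|u|.$$
It follows that $\sum_{l\ge2}|w^l(x)|\le C\varepsilon^{2s}\tau(x)\tau(y)$.

There is also a lower bound. If $u\ge\beta>0$ on $B_{i'}(\varepsilon_i)$ and $u\le C\beta$ on $B_{i'}(\varepsilon_i/2)$, then $w_i(u)\ge c\beta\tau_i$. Indeed, $K_iu$ dominates on a small fixed ball about $z_i$. Outside that ball, $w_i(u)=a_iG(\cdot,z_i)+o(b_i)$.

We now distinguish three cases.

- If $x,y$ lie in the same component, then $w^0(x)=0$ and
$$|w^1(x)|\le C\sum_i\tau_i(x)\tau_i(y)\le C\varepsilon^{2s}d(x,y)^{-2s}.$$
So $G(x,y)$ dominates.
- If their components are joined by the neck $(i,i')$, then $w^1(x)=0$ and
$$w^0(x)\ge c\,\varepsilon^{-2s}\tau_i(x)\tau_{i'}(y)\ge c'\tau(x)\tau(y).$$
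- If they lie in two different $N_j$, then $w^0(x)=0$ and $w^1(x)\ge c\,\tau(x)\tau(y)$.

In each case $G'(x,y)>0$ for small $\varepsilon$.

Finally, let $x,y$ be near $0$. By (4), on the ball removed from $N_j$,
$$GFG_y=(t_j\varepsilon)^{2s}\Gamma(z_j,y)A_j+o(\varepsilon^{2s}).$$
A second use of (4) gives the stated limit for $w^1$, and the remaining terms are $O(\varepsilon^{6s})$. The convergence is smooth because $(P_x+P_y)H'=0$. ∎

## 3. Proof of Theorem A

From now on $k\ge2$. Let $1\le q\le n-2$. The product $\mathbb H^{q+1}\times S^{n-q-1}$ is $\mathbb R^n\setminus\mathbb R^q$ with the metric $\varrho^{-2}|dx|^2$, where $\varrho$ is the distance to $\mathbb R^q$. Its scalar curvature is positive exactly when $n>2q+2$.

On functions that are spherical harmonics of degree $\ell$ in the second variable,
$$P=c\prod_{j=0}^{k-1}\big(\Delta_{\mathbb H}+\sigma_j(\sigma_j-q)\big),\qquad\sigma_j=s+\ell+2j,\quad c>0. \tag{10}$$
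This is a form of the factorization of Case and Malchiodi [CM]. To check it, note that by invariance $P$ acts on these functions as a polynomial in $\Delta_{\mathbb H}$. The polynomial is found by applying $\varrho^{s+2k}\Delta^k\varrho^{-s}$ to $\varrho^\sigma Y_\ell$, using
$$\Delta_{\mathbb H}\varrho^\sigma=\sigma(q-\sigma)\varrho^\sigma,\qquad \Delta(\varrho^aY_\ell)=(\ell-a)(\ell+a+n-q-2)\varrho^{a-2}Y_\ell .$$

**Lemma 6.** *There are a product $M=X^{q+1}\times S^{n-q-1}$, with $X$ closed and hyperbolic, and a nonconstant Laplace eigenfunction $\psi$ on $M$ such that*
$$P1=\beta_0,\qquad P\psi=\beta_1\psi,\qquad 0\le\beta_1<\beta_0 .$$
*In case 2 of the Supplement, $M$ can be chosen with positive scalar curvature.*

Gong, Li and Wei [GLW] used an eigenvalue below $P1$ to disprove a maximum principle for the sixth-order operator.

*Proof.* Suppose that $n$ is even, and take $q=s+3$. Then $\sigma_j-q=\ell+2j-3$. Consider functions constant on $X$. For $\ell=0$, exactly two factors of (10) are negative and none vanishes. For $\ell=1$, one factor vanishes. So we may take $\psi$ to be a first spherical harmonic. The scalar curvature is positive if $k\ge5$.

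Suppose that $n$ is odd. Take $q=s+2e-\frac32$, with $e$ even and $2\le e\le k$. For $\ell=0$ we have $\sigma_j-q=2(j-e)+\frac32$. Exactly $e$ of these numbers are negative, so $P1>0$.

By Millson [Mil], there are closed hyperbolic manifolds with positive first Betti number in every dimension. Their cyclic covers have arbitrarily small positive Laplace eigenvalues. It therefore suffices to show that the logarithmic derivative of (10) at $\Delta_{\mathbb H}=0$,
$$D=\sum_{j<k}\frac1{\sigma_j(\sigma_j-q)},$$
is negative. Choose $e\in\{k-1,k\}$. The only possible positive term is $2/(3\sigma_e)$, and it is outweighed by the term $-2/\sigma_{e-1}$.

If $n\le2k+19$, we may instead take $e=2$. Then $q\le12$, and
$$qD=\sum_{j<k}\Big(\frac1{\sigma_j-q}-\frac1{\sigma_j}\Big)\le-2+\frac23+\frac27+\frac2{11}+\frac2{15}+\frac2{19}+\frac2{23}<0.$$
With this choice the scalar curvature is positive for $k\ge4$. ∎

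*Proof of Theorem A, and of case 2 of its Supplement.* Take $M$ from Lemma 6. Choose $t\in(0,\infty]$ so that $V_0=\beta_0e^{-t\Delta}$ satisfies $V_0\psi=\beta_1\psi$. The kernel $V_0$ is strictly positive, and $P-V_0$ annihilates $1$ and $\psi$.

Choose a smooth $\phi\ge0$ that is $C^{2k}$-close to $\psi-\min\psi$ and vanishes at exactly one point $x_0$. Let $\Pi$ be the orthogonal projection onto $\mathcal K=\operatorname{span}(1,\phi)$. Then
$$(1-\Pi)(P-V_0)(1-\Pi)=P-V_1,$$
where the kernel $V_1$ is uniformly close to $V_0$. The null space of $P-V_1$ contains $\mathcal K$. Add to $V_1$ a small multiple of the projection onto the orthogonal complement of $\mathcal K$ in that null space. We may then assume that $V_1>0$ and $\ker(P-V_1)=\mathcal K$. Let $G_1$ be the Green function of $P-V_1$ on $\mathcal K^\perp$.

Fix $b$ larger than the mass of $G_1$ at $x_0$, and put
$$R(x,y)=a\big(\phi(x)+\phi(y)\big)-b .$$
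As an operator on $\mathcal K$, $R$ is invertible, and $R^{-1}\to0$ as $a\to\infty$. So $V=V_1-R^{-1}\Pi$ is a positive kernel for large $a$. The Green function of $P-V$ is $G_1+R$, and its mass at $x_0$ is negative.

The function $G_1-b$ is bounded below, and is positive near $(x_0,x_0)$. Away from that point, $\phi(x)+\phi(y)$ has a positive lower bound. Hence $G_1+R>0$ for large $a$. Corollary 4 completes the proof. ∎

## 4. Positive definite operators in dimension $2k+1$

In this section $n=2k+1$, so $s=\frac12$. We use (10) with $q=3$, and put $Z=\mathbb H^4\times\mathbb{RP}^{n-4}$.

### 4.1 The manifolds

Let $\mathbf G$ be the spin group of $x_1^2+\dots+x_4^2-\sqrt2\,x_5^2$. The group $\mathbf G(\mathbb Z[\sqrt2])$ acts properly and cocompactly on $\mathbb H^4$. On its congruence quotients, every nonzero Laplace eigenvalue satisfies
$$\lambda\ge\tfrac{25}{32}\big(3-\tfrac{25}{32}\big)>\tfrac54 . \tag{11}$$
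This is the bound of Burger and Sarnak [BS], combined with the Kim–Sarnak and Blomer–Brumley bounds for $GL_2$ [BB]; see the introduction of [KS].

**Lemma 7.** *There are closed manifolds $M_j=\Lambda_j\backslash Z$ such that the injectivity radius of $\Lambda_j\backslash\mathbb H^4$ tends to infinity, and $P\ge c>0$ on $L^2(M_j)$ uniformly in $j$.*

*Proof.* Put $e=2k-2$, so that $S^{n-4}\subset\mathbb R^e$. Choose a prime $l\equiv1\pmod{8e}$. Let $\Sigma$ be the group of maps $x\mapsto\alpha x+\beta$ of $\mathbb F_l$ with $\alpha^e=1$. It acts orthogonally and irreducibly on the real span of the functions $\cos(2\pi\alpha x/l)$ and $\sin(2\pi\alpha x/l)$ with $\alpha^e=1$. This space has dimension $e$, because $e$ is even. So $\Sigma$ acts on $S^{n-4}$ with no nonzero invariant harmonic of degree $2$.

The prime $l$ splits in $\mathbb Z[\sqrt2]$, and $\mathbf G(\mathbb F_l)\cong Sp_4(\mathbb F_l)\supset SL_2(\mathbb F_l)$. A group $\tilde\Sigma$ of upper triangular matrices in $SL_2(\mathbb F_l)$ maps onto $\Sigma$.

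Let $\Lambda_j$ consist of the elements of $\mathbf G(\mathbb Z[\sqrt2])$ that are trivial modulo $3^j$ and lie in $\tilde\Sigma$ modulo a fixed prime above $l$. By strong approximation, $\Lambda_j\to\Sigma$ is onto. Its kernel is a congruence subgroup. The principal congruence subgroups of level $3^j$ are normal and have trivial intersection. So for large $j$ the action on $\mathbb H^4$ is free, and the injectivity radius tends to infinity. Let $\Lambda_j$ act diagonally on $Z$.

Only even degrees $\ell$ occur on $M_j$. Lift to the congruence cover defined by the kernel of $\Lambda_j\to\Sigma$. This shows that every nonzero eigenvalue of $\Delta_{\mathbb H}$ satisfies (11), and that the eigenvalue $0$ does not occur for $\ell=2$.

Now $\sigma(\sigma-3)=-\frac54$ for $\sigma=\frac12$ and $\sigma=\frac52$, while $\sigma(\sigma-3)\ge\frac{27}4$ for $\sigma\ge\frac92$. So the factor $\Delta_{\mathbb H}-\frac54$ appears in (10) twice for $\ell=0$, once for $\ell=2$, and never for $\ell\ge4$. The uniform lower bound follows. ∎

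A *tube* $\mathcal T_R\subset M_j$ is the preimage of a ball of radius $R$ in $\Lambda_j\backslash\mathbb H^4$. For fixed $R$ and large $j$, we identify it with a subset of $Z$.

### 4.2 The mass

Let $d$ be the distance in $\mathbb H^4$, and $\theta$ the distance in $S^{n-4}$. In the product metric, the Euclidean fundamental solution becomes
$$\Gamma_\theta=(2\cosh d-2\cos\theta)^{-1/2}.$$
Let $I(\tau)$ be the average of $(1-\tau\xi_1)^{-1/2}$ over $\xi\in S^3$. It is even and convex, hence increasing on $[0,1]$, and
$$I(0)=1,\qquad I(1)=\frac2\pi\int_{-1}^1\sqrt{1+t}\,dt=\frac{8\sqrt2}{3\pi}.$$
Put
$$\Phi=(2\cosh d)^{-1/2}\,\frac{I(\tanh d)}{I(1)},\qquad G_Z=\Gamma_\theta+\Gamma_{\pi-\theta}-2\Phi .$$

The function $\Phi$ is a multiple of the spherical average of $\varrho^{1/2}$. So $\Delta_{\mathbb H}\Phi=\frac54\Phi$ and $P\Phi=0$. Thus $G_Z$ is a fundamental solution on $Z$, and its mass is
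$$\frac12-\frac{\sqrt2}{I(1)}=\frac12-\frac{3\pi}8<0 .$$
Since $I'(\tau)=O(|\log(1-\tau)|)$ as $\tau\to1$, we have $G_Z=O(d\,e^{-5d/2})$ as $d\to\infty$. This is square integrable at infinity.

**Lemma 8.** *Let $G_j$ be the Green function of $M_j$. For fixed $R$, we have $G_j-G_Z\to0$ uniformly on $\mathcal T_R\times\mathcal T_R$, uniformly in the choice of tube. In particular, $M_j$ has negative mass everywhere for large $j$.*

*Proof.* Take any sequence of poles $y$. By homogeneity, identify them with one point of $Z$. Let $\eta$ be a fixed cutoff equal to $1$ near $y$. Then $P(G_j(\cdot,y)-\eta G_Z(\cdot,y))$ is a fixed smooth function of compact support.

By Lemma 7, this difference is bounded in $L^2$, so it subconverges smoothly on compact sets. The resulting limit of $G_j(\cdot,y)-G_Z(\cdot,y)$ is an $L^2$ solution of $Pu=0$ on $Z$. It vanishes by (10), because $\Delta_{\mathbb H}\ge\frac94$ on $L^2(\mathbb H^4)$. ∎

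*Proof of case 1 of the Supplement to Theorem A.* Fix a large $j$ and write $G=G_j$. We claim that there is a smooth $\psi$ with $P\psi>0$ such that $G+\psi\otimes\psi$ is positive and has negative mass at some point.

If $G\ge0$, take $\psi$ to be a small positive constant. Otherwise there is a smooth $w$ with $Pw>0$ and $\min w<0$. After a small perturbation, $w$ has a unique minimum point $x_0$. Then $\phi=w-\min w$ satisfies $P\phi>0$, because $P1>0$.

Take $\psi=\eta+t\phi$, where $\eta>0$ and $\eta^2$ is less than the absolute value of the mass at $x_0$. The mass at $x_0$ stays negative. For large $t$,
$$G+\psi\otimes\psi\ge G+t\eta\big(\phi(x)+\phi(y)\big)>0.$$
This proves the claim.

Now set
$$V=\frac{P\psi\otimes P\psi}{1+\int\psi P\psi}>0 .$$
Direct multiplication gives $(P-V)^{-1}=G+\psi\otimes\psi$, which is positive definite. The scalar curvature of $M_j$ is positive for $k\ge4$. Apply Corollary 4. ∎

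### 4.3 Proof of Theorem C

Put $S=Y(S^n)$ and $\bar p=(p+1)/p$. We always have $Y(M_j)\le S$, and the infimum is attained if the inequality is strict [Ma]. So it suffices to prove that $Y(M_j)$ is not attained for large $j$.

*Step 1: an inequality on $Z$.* We claim that every compactly supported $f\in L^{\bar p}(Z)$ satisfies
$$\iint G_Z\,f\otimes f\le S^{-1}\|f\|_{\bar p}^2-\frac15\iint(2\cosh d)^{-1/2}|f|\otimes|f| . \tag{12}$$
By convexity, $\Gamma_\theta+\Gamma_{\pi-\theta}\ge2(2\cosh d)^{-1/2}\ge2\Phi$. So $G_Z\ge0$, and we may assume that $f\ge0$.

The sharp Hardy–Littlewood–Sobolev inequality [Li] states that $\iint\Gamma\, f\otimes f\le S^{-1}\|f\|^2_{\bar p}$. It is conformally invariant. Apply it to the lift of $f$ to the product of $\mathbb H^4$ with a hemisphere, and average over all hemispheres, as in Goemans–Williamson rounding. A random hyperplane separates two points at angle $\theta$ with probability $\theta/\pi$. So the inequality holds on $Z$ for the kernel
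$$\bar\Gamma=\Big(1-\frac\theta\pi\Big)\Gamma_\theta+\frac\theta\pi\,\Gamma_{\pi-\theta}.$$

With $\tau=1/\cosh d$, we have
$$(2\cosh d)^{1/2}(\bar\Gamma-G_Z)\ge\frac2{I(1)}-\left[\frac{\theta/\pi}{\sqrt{1-\tau\cos\theta}}+\frac{1-\theta/\pi}{\sqrt{1+\tau\cos\theta}}\right].$$
The bracket is convex in $\tau$ and equals $1$ at $\tau=0$. At $\tau=1$ it is at most $\sqrt2$, because $\sin(\theta/2)\ge\theta/\pi$ on $[0,\pi]$. Since $2/I(1)-\sqrt2>\frac15$, this proves (12).

*Step 2: minimizers stay in a bounded region.* Suppose that $Y_j=Y(M_j)$ is attained for infinitely many $j$, by $u=u_j$ with $\|u\|_{p+1}=1$. Put $f=|u|^{p-1}u$. Then
$$Pu=Y_jf,\qquad\|f\|_{\bar p}=1,\qquad\iint G_j\,f\otimes f=Y_j^{-1}\ge S^{-1}.$$
The $M_j$ have uniformly bounded geometry. By Lemma 7 and Gårding's inequality, $P$ is uniformly coercive on $W^{k,2}$. So $Y_j\ge c$, and $u$ is bounded in $W^{k,2}$.

Summing local Sobolev inequalities gives
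$$1\le C\sup_{\mathcal T_1}\|u\|^{p-1}_{L^{p+1}(\mathcal T_1)}.$$
We can therefore centre the tubes so that, along a subsequence,
$$\alpha=\lim_{R\to\infty}\lim_{j\to\infty}\int_{\mathcal T_R}|u|^{p+1}>0 .$$

We now use Lions's dichotomy argument. There are arbitrarily distant annuli $\mathcal T_{R+1}\setminus\mathcal T_R$ on which the limiting $W^{k,2}$ norm of $u$ is arbitrarily small. Cut $u$ there into two pieces, and apply the definition of $Y_j$ to each. This gives
$$1\ge\alpha^{2/(p+1)}+(1-\alpha)^{2/(p+1)}.$$
Hence $\alpha=1$.

*Step 3: the tail.* Fix a large $R$, and put $m=\int_{\mathcal T_R}|f|>0$. By Step 2 and the standard small-energy regularity estimate, $u$ is uniformly small outside $\mathcal T_{R-1}$.

Since $4k>n$, the operators $P^{-1}:L^2\to L^\infty$ are uniformly bounded. By duality, so are $P^{-1}:L^1\to L^2$. Therefore
$$\|u\|_2\le Cm+C\|u\|_2\sup_{M_j\setminus\mathcal T_R}|u|^{p-1},$$
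and so $\|u\|_2\le Cm$. Linear interior estimates give $|u|\le Cm$ outside $\mathcal T_R$. Consequently
$$\|f\|_{L^{\bar p}(M_j\setminus\mathcal T_R)}\le Cm^p .$$

*Step 4: conclusion.* The operators $G_j:L^{\bar p}\to L^{p+1}$ are uniformly bounded. For fixed $R'\ge R$, Lemma 8 and (12) give
$$S^{-1}\le S^{-1}-c_Rm^2+o(1)\Big(\int_{\mathcal T_{R'}}|f|\Big)^2+C\|f\|_{L^{\bar p}(M_j\setminus\mathcal T_{R'})},$$
where $c_R>0$ does not depend on $R'$. Letting $j\to\infty$ and then $R'\to\infty$ shows that $m\to0$.

Taking $R'=R$ now gives $(c_R-o(1))m^2\le Cm^p$. This is impossible, since $p=4k+1>2$. Together with Lemmas 7 and 8, this proves Theorem C. ∎

## 5. Proof of Theorem B

Fix an integer $N=N(n,k)$ large enough that the coefficients of $P_g$ and the usual parametrix are controlled by the $C^N$ norm of $g$.

Among smooth metrics, admissibility is $C^N$-open. Indeed, invertibility is open, and $G_g$ varies continuously away from the diagonal. Near the diagonal, $G_g$ differs from a cutoff of $d_g^{-2s}$ by $P_g^{-1}$ of a term $O(d_g^{2-n})$. That term is bounded in $L^q$ for some $q>1$. Global $L^q$ estimates and rescaled interior estimates then give $G_g=d_g^{-2s}(1+o(1))$, locally uniformly in $g$.

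Let $\iota(x_1,x')=(x_1,-x')$ on $\mathbb R\times\mathbb R^{n-1}$. We consider admissible manifolds with an isometric involution, also called $\iota$. We require a coordinate ball about a point $0$ in which the metric is Euclidean and the involution is this linear map. Define
$$A(t)=H(te_1,te_1),\qquad B(t)=\sum_i\partial_{y_i}^2H(te_1,te_1),\qquad\kappa=\partial_{y_2}\partial_{y_3}H(0,0).$$
Call such a metric **$m$-degenerate** if
$$A(t)=O(t^m),\qquad B(0)<0,\qquad\kappa\ne0.$$

### 5.1 A degenerate starting metric

**Lemma 9.** *For every $m$ there is an $m$-degenerate LCF manifold that is not simply connected. It can be chosen with the properties in the Supplement.*

*Proof.* For $H=\Gamma(\cdot,z)\otimes\Gamma(\cdot,z)$, let
$$\mathbf v(z)=\big(A(0),\dots,A^{(m-1)}(0),B(0),\kappa\big)\in\mathbb R^{m+2}.$$
Up to nonzero constants, its entries are
$$|z|^{-4s-l}C_l^{(2s)}(z_1/|z|)\quad(0\le l<m),\qquad|z|^{-4s-2},\qquad z_2z_3|z|^{-4s-4},$$
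where the $C_l^{(2s)}$ are Gegenbauer polynomials. The constant for $B(0)$ is $-4s(k-1)\neq0$. These functions are analytic, $\iota$-invariant and linearly independent.

By Cramer's rule, for generic points $z^1,\dots,z^{m+2}$ in $\{z_2>0\}$, the vectors $\mathbf v(z^j)$ form a basis and
$$(0,\dots,0,-1,1)=\sum_j\mu_j\mathbf v(z^j)\qquad\text{with all }\mu_j\ne0 .$$

Attach a copy of $N_j$ to the sphere at $z^j$, and another at $\iota z^j$, symmetrically. If $\mu_j>0$, take $N_j=\mathbb{RP}^n$, which has positive mass. If $\mu_j<0$, take the manifold of Theorem A, marked at a point of negative mass.

In Lemma 5, let the vector $(2t_j^{4s}A_j)_j$ range over a small closed ball about $(\mu_j)_j$. The data $\varepsilon^{-4s}(A(0),\dots,\kappa)$ of the connected sum depend continuously on this vector. As $\varepsilon\to0$, they converge uniformly to the linear isomorphism with columns $\mathbf v(z^j)$. By Brouwer's theorem, they take the value $(0,\dots,0,-1,1)$ when $\varepsilon$ is small.

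Lemma 3, applied to $P$ and to the conformal Laplacian, gives the additional properties. ∎

### 5.2 Raising the degeneracy and creating sign changes

**Lemma 10.** *Let $g$ be $m$-degenerate, with $m\ge\max(N+3,\,n+5)$, and let $\eta>0$. There are $\rho>0$ and $(m+1)$-degenerate metrics $g_\beta$, $0<\beta\le1$, with the following properties.*

- *They lie in a $C^\infty$-compact set of admissible metrics that are Euclidean on $|x|\le\rho$.*
- *They satisfy $\|g_\beta-g\|_{C^{m-3}}<\eta$, and $B_{g_\beta}(t)\le-c<0$ for $|t|\le\rho/2$.*
- *Uniformly in $\beta$,*
$$A_{g_\beta}(\rho\tau)=\rho^m\tau^{m+1}\big[(\tau-2\beta)(4\beta-\tau)+O(\tau^3)\big]. \tag{13}$$

*Proof.* Let $h$ be a symmetric $2$-tensor with compact support in $\mathbb R^n$. Let $\dot P_h$ be the linearization of $\sqrt{\det g}\,P_g$ at the Euclidean metric, in the direction $h$. It is a symmetric differential operator.

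The part of the $Q$-curvature that is linear in the curvature is a nonzero multiple of $\Delta^{k-1}\mathrm{Scal}$; see [Ju]. Hence
$$\int w\,\dot P_h1=c\int h_{ij}\big(\partial_i\partial_j\Delta^{k-1}w+\delta_{ij}\Delta^kw\big),\qquad c\ne0. \tag{14}$$

*Step 1: the model variation.* Let $q(Z)=\frac12\nabla_y^2H(0,0)(Z,Z)$. Its harmonic part $q_0$ is nonzero, because $\kappa\ne0$. Let $h$ be supported away from $0$.

The inversion $Z\mapsto Z/|Z|^2$ sends $|Z|^{-2s}$ to $1$, and sends $q$ to $w=|Z|^{-2s-4}q$. Conformal invariance and (14) give
$$\int|Z|^{-2s}\dot P_h|Z|^{-2s}=0,\qquad\int|Z|^{-2s}\dot P_hq=\int\langle h,\Theta\rangle. \tag{15}$$
Here $\Theta$ is a smooth $\iota$-invariant tensor on $\mathbb R^n\setminus\{0\}$, homogeneous of degree $2-n$.

We check that $\Theta\not\equiv0$. We have $\Delta^{k-1}|Z|^{-2s-2}=0$ and
$$\Delta(|Z|^aq_0)=-a(a+n+2)|Z|^{a-2}q_0 .$$
Use the latter for $a=2j-n-4$, with $j=k,\dots,2$. It shows that $\Delta^{k-1}w$ is a nonzero multiple of $|Z|^{-n-2}q_0$. This function is harmonic and has nonzero Hessian, so $\Theta\not\equiv0$ by (14).

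Since $\Theta$ decays along lines parallel to $e_1$, no derivative $\partial_1^l\Theta$ vanishes identically. These derivatives have distinct degrees of homogeneity, so they are linearly independent on $1<|Z|<2$.

We can therefore choose a space $\mathcal H$, of dimension $m+4$, of $\iota$-invariant tensors supported in this annulus, with the following property. The map sending $h\in\mathcal H$ to the $(m+3)$-jet at $\tau=0$ of
$$\Psi_h(\tau)=-2\int\langle h(Z),\Theta(Z-\tau e_1)\rangle\,dZ$$
is an isomorphism.

*Step 2: the actual variation.* For $h$ in a bounded subset of $\mathcal H$, put
$$g'=g+\epsilon\,h_{ij}(x/\rho)\,dx^idx^j,\qquad\epsilon=\rho^{m-2}.$$
Then $\|g'-g\|_{C^{m-3}}=O(\rho)$, so $g'$ is admissible for small $\rho$.

Rescale by $x=\rho X$. The Green function of $g$ becomes
$$\tilde G_X(Z)=\Gamma(X,Z)+\rho^{2s}H(\rho X,\rho Z).$$
The operator changes by $\epsilon\dot P_h+O(\epsilon^2)$, with coefficients supported in the annulus. There, $\tilde G$ maps $L^2$ to $W^{2k,2}$ uniformly in $\rho$. So the Neumann series gives, smoothly for $|X|,|X'|\le\frac12$,
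$$\rho^{2s}(H_{g'}-H_g)(\rho X,\rho X')=-\epsilon\int\tilde G_X\,\dot P_h\tilde G_{X'}+O(\epsilon^2). \tag{16}$$
In particular, $B$ and $\kappa$ change by $O(\rho^{m-4-2s})=O(\rho)$.

The symmetry of $H$ and its $\iota$-invariance give $\nabla_yH(te_1,te_1)=\frac12A'(t)e_1$. Since $A(t)=O(t^m)$, for $X=\tau e_1$ we have
$$\tilde G_X=\Gamma(X,\cdot)+\rho^{2s+2}\big(q(\cdot-X)+O(\rho)\big).$$
Insert this into (16), and use (15) translated to $X$. We obtain, smoothly for $|\tau|\le\frac12$,
$$\rho^{-m}A_{g'}(\rho\tau)=\frac{A_g^{(m)}(0)}{m!}\tau^m+\Psi_h(\tau)+O(\rho).$$

Fix a large closed ball in $\mathcal H$, and then a small $\rho$. By Brouwer's theorem, for each $\beta\in(0,1]$ some $h$ in this ball makes the $(m+3)$-jet of the left side equal to $\tau^{m+1}(\tau-2\beta)(4\beta-\tau)$. Let $g_\beta$ be the corresponding metric. Taylor's theorem gives (13). ∎

### 5.3 A sign change produces a concentrated solution

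**Lemma 11.** *Let $g_\beta$ be as in Lemma 10, and let $L>0$. For sufficiently small $\beta$, there is a $C^N$-neighbourhood of $g_\beta$ in which every smooth $\iota$-invariant metric has a solution of (1) with $\max u>L$.*

*Proof.* We use a Lyapunov–Schmidt reduction for the functional
$$J(u)=\frac12\int uPu-\frac1{p+1}\int u_+^{p+1}$$
on the $\iota$-invariant functions in $W^{k,2}$. The number $\rho$ is fixed. All estimates are uniform in $\beta$ and in $|t|\le\rho/2$.

Let
$$U=c\,\mu^s(\mu^2+|x-te_1|^2)^{-s}$$
be the standard solution of $PU=U^p$ on $\mathbb R^n$, and let $J_0$ be its energy. Let $\chi$ be a radial cutoff supported in $|x|<\rho$ and equal to $1$ on $|x|\le3\rho/4$. Put $\hat U=G(\chi U^p)$.

*Step 1: energy and error.* On the support of $\chi$ we have $\hat U=U+\psi$, where
$$\psi=H(\chi U^p)+O(\mu^{s+2k}),\qquad|\psi|\le C\mu^s\big(|A(t)|+|x-te_1|+\mu^2\big).$$
Elsewhere $\hat U=O(\mu^s)$. On $|x|<\rho$, direct integration gives
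$$\int U^{p-1}|x-te_1|^j\le C\mu^{\min(2k,\,2s+j)}|\log\mu|,$$
$$\big\|U^{p-1}|x-te_1|^j\big\|_{(p+1)/p}\le C\mu^{\min(2k,\,s+j)}|\log\mu| .$$
Since $k\ge2$, both $\int U^{p-1}\psi^2$ and $\|J'(\hat U)\|^2$ are therefore $\mu^{2s}\,o(|A(t)|+\mu^2)$ as $\mu\to0$. Moreover,
$$J(\hat U)=J_0-\frac12\iint H\,\chi U^p\otimes\chi U^p+O\Big(\mu^n+\int U^{p-1}\psi^2\Big).$$
Expand $H$ to second order about $(te_1,te_1)$. The function $U^p$ has finite third moments, because $2k>3$. So there are constants $c_1,c_2>0$ such that
$$J(\hat U)=J_0-\mu^{2s}\big[c_1A(t)+c_2\mu^2B(t)+o(|A(t)|+\mu^2)\big]. \tag{17}$$

*Step 2: reduction.* Put $\partial_1=\mu\partial_\mu$ and $\partial_2=\mu\partial_t$. Let $\mathcal N$ be the space of invariant $\varphi$ such that $\int\varphi\,\chi U^{p-1}\partial_iU=0$ for $i=1,2$.

For small $\mu$, the restriction of $J''(\hat U)$ to $\mathcal N$ is uniformly invertible. Suppose not. Then there are unit vectors $\varphi\in\mathcal N$, with $\mu\to0$, such that
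$$P\varphi-p\hat U^{p-1}\varphi=\sum_i\gamma_i\,\chi U^{p-1}\partial_iU+o(1)\quad\text{in }W^{-k,2},$$
with bounded $\gamma_i$. Rescale and pass to a weak limit on $\mathbb R^n$. Testing the limit equation with $\partial_iU$ shows that $\gamma_i\to0$.

The finite-energy null space of $P-pU^{p-1}$ is spanned by the derivatives of $U$ with respect to scale and centre [BWW]. Invariance and the constraints then force the weak limit to vanish. Hence $\hat U^{p-1}\varphi\to0$ and $P\varphi\to0$ in $W^{-k,2}$. This contradicts the invertibility of $P$.

The implicit function theorem now gives $\varphi\in\mathcal N$, of class $C^1$ in $(\mu,t)$, such that
$$J'(\hat U+\varphi)=\sum_i\gamma_i\,\chi U^{p-1}\partial_iU,\qquad\|\varphi\|\le C\|J'(\hat U)\| .$$
The reduced energy $\mathcal E(\mu,t)=J(\hat U+\varphi)$ differs from $J(\hat U)$ by $O(\|J'(\hat U)\|^2)$. So it also has the expansion (17).

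Differentiating the constraints gives
$$\partial_j\mathcal E=\sum_i\gamma_i\Big(\int U^{p-1}\partial_iU\,\partial_jU+o(1)\Big),$$
and this matrix is invertible. Thus every critical point of $\mathcal E$ gives a weak solution $u=\hat U+\varphi$ of $Pu=u_+^p$. It is a classical solution by the usual regularity theory [Ma], and it is positive because $G>0$. Its $L^{p+1}$ norm on $|x-te_1|<\mu$ is bounded below, so $\max u\ge c\mu^{-s}$.

*Step 3: an interior minimum.* Fix a small $\mu_1$ with $c\mu_1^{-s}>L$. Then take $\beta$ small, and consider the rectangle
$$0<\mu\le\mu_1,\qquad\rho\beta\le t\le5\rho\beta .$$
By (13), $A$ is negative at $\rho\beta$ and at $5\rho\beta$, and positive at $3\rho\beta$. On the whole interval, $|A|$ is much smaller than $\mu_1^2$. Since $B\le-c$, the expansion (17) shows that:

- $\mathcal E>J_0$ on the two sides and on the top of the rectangle;
- $\mathcal E(\mu,3\rho\beta)<J_0$ for small $\mu$;
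- $\mathcal E\to J_0$ uniformly as $\mu\to0$.

So on some compact subrectangle, the minimum of $\mathcal E$ is strictly less than its minimum on the boundary.

Finally, perturb the metric invariantly and slightly in $C^N$, keeping $\hat U$ and $\mathcal N$ fixed. On this compact rectangle the reduction persists, and $\mathcal E$ changes uniformly little. The interior minimum therefore persists, and it gives the required solution. ∎

### 5.4 The limit metric

Let $m_0=\max(N+3,\,n+5)$, and take an $m_0$-degenerate manifold $(M,g_0)$ from Lemma 9. We work among smooth $\iota$-invariant metrics on $M$.

Choose a closed $C^N$-ball $\mathcal U_0$ about $g_0$ that consists of admissible metrics. The properties in the Supplement are also open, so we may assume that they hold throughout $\mathcal U_0$ when they apply.

Suppose that $g_j$ is $(m_0+j)$-degenerate and that $\mathcal U_j$ is a closed $C^N$-ball about it. Lemmas 10 and 11 give an $(m_0+j+1)$-degenerate metric $g_{j+1}$, and a closed $C^N$-ball $\mathcal U_{j+1}\subset\mathcal U_j$ about it, such that:

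- $\|g_{j+1}-g_j\|_{C^{m_0+j-3}}<2^{-j}$;
- every metric in $\mathcal U_{j+1}$ has a solution of (1) with maximum greater than $j$.

The metrics $g_j$ converge in $C^\infty$ to a metric that lies in every $\mathcal U_j$. This metric is admissible, and its solutions of (1) are unbounded. Since $M$ is not simply connected, Theorem B and its Supplement follow. ∎
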